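\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\EE{\mathbb E}
\def\g{\mathfrak g}\def\HH{\mathcal H}\def\DD{\mathcal D}\def\TT{\mathcal T}
\def\FF{\mathcal F}\def\PP{\mathsf P}\def\ad{\operatorname{ad}}\def\Fr{\mathrm{Fr}}
\def\wt{\widetilde}\def\la{\langle}\def\ra{\rangle}\def\qed{\hfill$\square$}
\def\sect#1{\bigskip\begin{center}\bf #1\end{center}}
\begin{document}

\begin{center}\bf
CLASSIFICATION OF SIMPLE UNITARY HARISH-CHANDRA MODULES\\
OVER THE DIFFEOMORPHISM GROUPS OF CLOSED MANIFOLDS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf ABSTRACT.} Let a compact connected Lie group $K$ act on a closed connected manifold $M$ of dimension at least two. We classify the irreducible smooth unitary representations of the universal cover of $\mathrm{Diff}_0(M)$ in which every $K$-type has finite multiplicity. Nontrivial ones exist only when $K$ is transitive, and they are modules of tensor fields. This settles the unitary case of the analogue of Kac's conjecture on all closed manifolds, and shows that unitary modules of highest weight type are peculiar to the circle. For the sphere $S^n$ the parameter set is the unitary dual of the double cover of $GL^+(n,\R)$.

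{\bf KEYWORDS:} Diffeomorphism group, Harish-Chandra module, unitary representation, tensor module, high rank Virasoro algebra.

\sect{\S1. Introduction}

The Virasoro algebra is the central extension of the Lie algebra of trigonometric vector fields on the circle. Its unitary highest weight modules are basic in conformal field theory, and they integrate to projective representations of the diffeomorphism group [3]. A high rank Virasoro algebra is attached in the same way to a constant vector field on a torus. Modulo its center, it has a basis $L_\mu$ indexed by a finitely generated subgroup of $\C$, and it acts on densities through the modules $A_{a,b}$ of the intermediate series:
$$[L_\mu,L_\nu]=(\nu-\mu)L_{\mu+\nu},\qquad L_\mu x_\nu=(a+\nu+b\mu)x_{\mu+\nu}.\eqno(1.1)$$
In both cases, to ask for finite dimensional weight spaces is to ask for finite multiplicities under a compact group of diffeomorphisms. In this form the condition makes sense on any manifold.

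Let $M$ be a closed connected manifold of dimension $n$, and let $G$ be the universal cover of the identity component of its diffeomorphism group. This is a Fr\'echet--Lie group whose Lie algebra $\g$ consists of the smooth vector fields. Let $K$ be a compact connected Lie group acting smoothly on $M$. Its universal cover $\wt K$ maps to $G$. Fix $x_0\in M$, with stabilizers $G_0\subset G$ and $\wt L\subset\wt K$.

Let $\Fr$ be a connected component of the frame bundle of $M$. Its universal cover $\wt\Fr$ is a principal bundle over $M$. The structure group $J$ is an extension of $GL^+(n,\R)$, or of $GL(n,\R)$ if $M$ is not orientable, by $\pi_1(\Fr)$. The group $G$ acts transitively on $\wt\Fr$ by bundle automorphisms. A point $p$ over $x_0$ therefore gives a surjective homomorphism
$$\gamma:G_0\to J,\qquad gp=p\gamma(g).\eqno(1.2)$$

{\bf Definition 1.1.} (1) A {\it unitary $G$-module} is a continuous unitary representation $\pi$ of $G$ on a Hilbert space $H$ in which the space $H^\infty$ of smooth vectors is dense. It is {\it simple} if $H\ne0$ and its only closed invariant subspaces are $0$ and $H$.\\
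(2) A unitary representation of $\wt K$ or $\wt L$ is {\it admissible} if it is a Hilbert sum of finite dimensional irreducible representations with finite multiplicities. A {\it unitary Harish-Chandra module} is a unitary $G$-module which is admissible for $\wt K$.\\
(3) For a unitary representation $E$ of $J$, the {\it tensor module} $\TT(E)$ is the space of square integrable half-densities on $M$ with values in the Hilbert bundle $\wt\Fr\times_JE$, with the natural action of $G$.\qed

Kac [8] conjectured that the simple Harish-Chandra modules of the Virasoro algebra are the highest weight modules, the lowest weight modules and those of the intermediate series. Chari and Pressley [2] proved the unitary case, and Mathieu [13] the general one. Su [17] extended the dichotomy to high rank, and the classification there was completed in [18,\,11]. Billig and Futorny [1] treated all vector fields on a torus; see also [4,\,10]. These results rest on a grading by a lattice, that is, on the symmetry group being a torus.

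For diffeomorphism groups, large families of irreducible unitary representations were constructed by Ismagilov [6], Kirillov [9], and Vershik, Gelfand and Graev [19]. The tensor modules are the simplest of them. Janssens and Niestijl [7] showed that for $n\ge2$ there are no nontrivial representations of generalized positive energy. It is natural to ask what the Harish-Chandra condition alone allows. We answer this for every $M$ and $K$.

{\bf Theorem 1.2.} {\it Let $n\ge2$.\\
(1) If $K$ is not transitive on $M$, the only simple unitary Harish-Chandra module is the trivial one.\\
(2) If $K$ is transitive, then $E\mapsto\TT(E)$ is a bijection from the equivalence classes of irreducible unitary representations of $J$ that are admissible for $\wt L$ onto the equivalence classes of nontrivial simple unitary Harish-Chandra modules.}

{\bf Corollary 1.3.} {\it Let $n\ge2$.\\
(1) For $M=S^n$ and $K=SO(n+1)$, the nontrivial simple unitary Harish-Chandra modules correspond bijectively to all irreducible unitary representations of the connected double cover of $GL^+(n,\R)$.\\
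(2) For $M=K=\R^n/\Z^n$, they are the spaces of densities of weight $b$, with $\operatorname{Re}b=\frac12$, twisted by a unitary flat line bundle. In particular their weight spaces are one dimensional.}

{\bf Remark 1.4.} No growth condition is imposed on the multiplicities. The proof measures the total effect $N(h)$, on a fixed vector, of all vector fields that vary at a small scale $h$. Finite multiplicities force $N(h)$ to grow at most about like $h^{-1}$, in every dimension. The unitary highest weight modules of the Virasoro algebra have exactly this growth. On the other hand, any power growth slower than $h^{-n}$ produces vectors fixed by all flows supported in a ball. This is what separates $n\ge2$ from the circle. Unitarity is used throughout, and we do not treat the non-unitary problem.\qed

The main work is in \S2. The commutator estimates there are in the spirit of Nelson [16], and the last step is a form of Mautner's argument [14]. The use of locally fixed vectors to analyze representations of diffeomorphism groups, as in \S3, goes back to Ismagilov [6]. We give full proofs of what we need.

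\sect{\S2. Locally fixed vectors}

Suppose that $n\ge2$ and that $H$ is a simple unitary Harish-Chandra module. Write $T(X)=d\pi(X)$ for $X\in\g$, and $gX$ for the push-forward of $X$ by $g\in G$. We give $\g$ the bracket of the Lie group $G$, so that $T$ is a representation on $H^\infty$ by skew-symmetric operators. We use the standard properties of smooth vectors [15]. In particular, $T(X_1)\cdots T(X_k)w$ is jointly continuous in the $X_i$, and along a smooth path $\frac d{dt}\pi(g_t)w=\pi(g_t)T(g_t^{-1}\dot g_t)w$.

The kernel of $\wt K\to K$ maps to the center of $G$, so it acts by scalars. Now $\wt K$ is the product of a compact group and a vector group. Hence, multiplying $\pi|_{\wt K}$ by a unitary character, we get a representation $\rho$ of a finite cover of $K$. We replace $K$ by this cover, and we fix a $K$-invariant Riemannian metric on $M$.

Let $V_\tau$ be the isotypic components of $\rho$, let $P_\tau$ be their projections, and let $V=\bigoplus V_\tau$ be the algebraic sum. The space $P_\tau H^\infty\subset H^\infty$ is dense in the finite dimensional space $V_\tau$, so $V\subset H^\infty$. The $K$-finite vector fields are dense in $\g$ and preserve $V$. Fix a unit vector $v$ in some $V_{\tau_0}$. The span of $\pi(G)v$ is dense, and so
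$$V=\operatorname{span}\{P_\tau\pi(g)v\mid \tau\in\widehat K,\ g\in G\}.\eqno(2.1)$$

{\bf Lemma 2.1.} {\it Let $q:V\to V$ be symmetric and commute with $K$. If $[q,[q,T(Y)]]=0$ for all $K$-finite $Y\in\g$, then $q$ is a scalar.}

{\bf Proof.} The operator $q$ is diagonalizable, since it preserves each $V_\tau$. If $w,w'$ are eigenvectors with eigenvalues $a\ne a'$, then $(a-a')^2\la T(Y)w,w'\ra=0$, first for $K$-finite $Y$ and then for all $Y$. So the projection $\Pi$ onto the closure of an eigenspace satisfies
$$\la\Pi T(Y)w,w'\ra+\la\Pi w,T(Y)w'\ra=0\qquad(w,w'\in V).$$
Let $f_i$ be a $K$-finite approximate identity on $K$. For $w\in H^\infty$ we have $\rho(f_i)w\in V$, $\rho(f_i)w\to w$ and $T(Y)\rho(f_i)w\to T(Y)w$. Hence the identity extends to $H^\infty$. It shows that $\la\Pi\pi(g_t)w,\pi(g_t)w'\ra$ is constant along smooth paths in $G$. Thus $\Pi$ commutes with $G$, and $\Pi=1$.\qed

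For an open set $U\subset M$, let $H^U$ be the space of vectors fixed by $\exp Y$ for all $Y\in\g$ with compact support in $U$. The purpose of this section is the following result.

{\bf Lemma 2.2.} {\it There is a nonempty open set $U$ with $H^U\ne0$.}

The proof needs some preparation and three further lemmas. Choose $r_0$ such that
$$\|T(X_1)\cdots T(X_i)w\|\le C_w\|X_1\|_{C^{r_0}}\cdots\|X_i\|_{C^{r_0}}\qquad(1\le i\le k)\eqno(2.2)$$
holds for $w=v$ and $k=3$. Let $\DD_k$ be the space of smooth vectors satisfying (2.2). It is stable under $G$ and under the $P_\tau$, so $V\subset\DD_3$ by (2.1). Also $T(X)\DD_k\subset\DD_{k-1}$. Put
$$r=r_0+2n+2,\qquad m=n+2.$$

Let $0<h\le1$. {\it From now on, constants $C$ do not depend on $h$.} They may depend on vectors, fields and group elements that have been fixed. Let $\Delta=\nabla^*\nabla$ be the connection Laplacian on vector fields, and let $\Lambda=1+h^2\Delta$. For $s\in\Z$, let $\HH^s$ be the completion of $\g$ for the norm
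$$\|X\|_s^2=h^{-n-2}(\Lambda^sX,X)_{L^2}.$$
For $s\ge0$ this is equivalent, uniformly in $h$, to $h^{-n-2}\sum_{j\le s}h^{2j}\|\nabla^jX\|^2_{L^2}$. So $G$ acts on $\HH^s$ with bounds uniform in $h$ and on compact subsets of $G$. The group $K$ acts by isometries, and fields with disjoint supports are orthogonal.

Put $|X|=\sum_{j=0}^{r+1}h^{j-1}\sup|\nabla^jX|$. Let $|X|'$ be the same sum with the term $j=0$ replaced by $\sup|X(x)|$. Then $|X|'\le|X|$, and $|Y|'\le C$ for a fixed field $Y$. We have
\begin{align*}
h^{j-1}|\nabla^jX(x)|&\le C\|X\|_s\qquad(s>j+n/2),\tag{2.3a}\\
\|[X,Z]\|_r&\le C|X|\,\|Z\|_{r+1},\tag{2.3b}\\
|([X,Z],Z)_r|&\le C|X|'\,\|Z\|_r^2.\tag{2.3c}
\end{align*}
The first is Sobolev's inequality on a ball of radius $h$, and the second is the Leibniz rule. For the third, expand $\Lambda^r$ in powers of $h^2\Delta$, and write $(\Delta^jZ',Z)=(\partial_jZ',\partial_jZ)$, where $\partial_j$ is $\Delta^{j/2}$ or $\nabla\Delta^{(j-1)/2}$. Then $\partial_j[X,Z]$ equals $\pm\nabla_X\partial_jZ$ plus terms bilinear in $\nabla^iX$ and $\nabla^lZ$ with $l\le j$ and $i+l\le j+1$. The first term is handled by $\int\la\nabla_Xu,u\ra=-\frac12\int(\operatorname{div}X)|u|^2$, and the others are estimated directly.

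For an operator $B$ on $\HH^r$, put $\delta_XB=(\ad X)B+B(\ad X)^*$, with the adjoint taken in $\HH^r$. Let $S=\Lambda^{-m}$. For a fixed $Y\in\g$ and all $X\in\g$, the operator norms on $\HH^r$ satisfy
$$\|\delta_X1\|\le C|X|',\qquad\|\delta_X\delta_YS\|\le C|X|.\eqno(2.4)$$
The first bound is (2.3c). For the second, note that the $L^2$-adjoint of $\ad Y$ is $-\ad Y+b$, with $b$ of order zero. Hence
$$\delta_YS=[\ad Y,\Lambda^{-m-r}]\Lambda^r+\Lambda^{-m-r}b\Lambda^r.$$
The commutator $[\ad Y,\Lambda]$ is $h^2$ times a fixed differential operator of order two, so it is uniformly bounded from $\HH^{s+2}$ to $\HH^s$. Expanding $[\ad Y,\Lambda^{-m-r}]$ in terms of it, we see that the self-adjoint operator $\delta_YS$ is uniformly bounded from $\HH^s$ to $\HH^{s+2m}$ for each $s$. Now apply (2.3b).

Let $\{X_a\}$ be an orthonormal basis of $\HH^r$ consisting of eigenfields of $\Delta$, with eigenvalues $\lambda_a$. For bounded $B$ and $w,w'\in\DD_1$, define
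$$Q_B(w,w')=\sum_a\la T(BX_a)w,T(X_a)w'\ra,\qquad N(h;w)=Q_1(w,w),\qquad N'(h;w)=Q_S(w,w).$$
Thus $N(h;w)$ and $N'(h;w)$ are the squared Hilbert--Schmidt norms of $X\mapsto T(X)w$ on $\HH^r$ and on $\HH^{r+m}$. They are finite by (2.2) and Weyl's law. We have $N'\le N$ and
$$|Q_B(w,w')|\le\|B\|\,N(h;w)^{1/2}N(h;w')^{1/2}.\eqno(2.5)$$
Write $N(h)=N(h;v)$ and $N'(h)=N'(h;v)$. The forms $Q_1$ and $Q_S$ are $K$-invariant. So are their partial sums over $\lambda_a\le\lambda$, and hence different isotypic components are orthogonal for them. From the bounds for $G$ on $\HH^r$ and from (2.1), we get
$$N(h;\pi(g)w)\le C_gN(h;w)\quad(w\in\DD_1),\qquad N(h;w)\le C_\tau N(h)\|w\|^2\quad(w\in V_\tau).\eqno(2.6)$$

If $B$ is one of $1$, $S$, $\delta_YS$, and $w,w'\in\DD_2$, then
$$Q_B(T(X)w,w')+Q_B(w,T(X)w')=-Q_{\delta_XB}(w,w').\eqno(2.7)$$
Indeed, move $T(X)$ to the left in both terms and use its skew-symmetry. What remains is
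$$-\sum_a\la T([X,BX_a])w,T(X_a)w'\ra-\sum_a\la T(BX_a)w,T([X,X_a])w'\ra.$$
In the second sum, expand $[X,X_a]$ in the basis and interchange the summations. For fixed $h$, the coefficients are $O((1+\lambda_a)^{1/2})$, while $\|T(BX_a)w\|$ and $\|T(X_a)w'\|$ are $O((1+\lambda_a)^{-(n+2)/2})$ by (2.2). So the double series converges absolutely, and (2.7) follows.

{\bf Lemma 2.3.} {\it Let $h_i\to0$ and $N(h_i)\ge h_i^{-1}$. After passing to a subsequence, there is a number $\kappa$ such that $N'(h_i;\pi(g)v)/N(h_i)\to\kappa$ for every $g\in G$.}

{\bf Proof.} Write $h=h_i$ and $N=N(h)$. The form $Q_S$ defines an operator $Q$ on $V$ commuting with $K$. By (2.6), $Q/N$ is bounded on each $V_\tau$. So we may assume that $Q/N$ converges on every $V_\tau$ to an operator $q$. We first show that $q$ is a scalar.

Let $\zeta_a$ be independent standard Gaussian variables, and put
$$X=\sum_{\lambda_a\le\lambda}\zeta_a\Lambda^{-m/2}X_a,\qquad Q^\lambda=-\EE\,T(X)^2.$$
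The operator $Q^\lambda$ commutes with $K$. On $V$ it satisfies $0\le Q^\lambda\le Q$, and it tends to $Q$ as $\lambda\to\infty$. The estimates below are uniform in $\lambda$.

The fields $\Lambda^{-m/2}X_a$ are orthonormal in $\HH^{r+m}$. By (2.3a), the Gaussian vectors $h^{j-1}\nabla^jX(x)$ with $j\le r+2$ have bounded variance, and hence bounded moments of each order. Apply the scaled Sobolev inequality $\sup|f|^p\le Ch^{-n}\int(|f|^p+|h\nabla f|^p)$ with $p=4n$. It gives $\EE|X|^{4n}\le Ch^{-n}$, and so
$$\EE|X|^2\le Ch^{-1/2}\le CN^{1/2}.\eqno(2.8)$$

Fix $w\in V$, and put $\Theta(w)=\EE\,N(h;T(X)w)$, which is finite. By (2.7),
$$\Theta(w)=Q_1(Q^\lambda w,w)-\EE\,Q_{\delta_X1}(T(X)w,w).$$
The vector $Q^\lambda w$ lies in a fixed finite sum of spaces $V_\tau$ and has norm at most $CN$. So the first term is at most $CN^2$ by (2.6). By (2.4), (2.5) and (2.8), the second is at most $CN^{1/4}\Theta(w)^{1/2}N^{1/2}$. Therefore
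$$\Theta(w)\le CN^2.\eqno(2.9)$$

Now fix a $K$-finite field $Y$, and put $R=[Q,T(Y)]$ and $B=\delta_YS$. For $w,w'\in V$, (2.7) gives $\la Rw,w'\ra=-Q_B(w,w')$. Two more applications of (2.7) give
\begin{align*}
\la[Q^\lambda,R]w,w'\ra&=\EE\bigl(Q_B(w,T(X)^2w')-Q_B(T(X)^2w,w')\bigr)\\
&=\EE\bigl(Q_{\delta_XB}(T(X)w,w')-Q_{\delta_XB}(w,T(X)w')\bigr).
\end{align*}
By (2.4), (2.5), (2.8) and (2.9), this is $O(N^{7/4})$. Let $\lambda\to\infty$, divide by $N^2$, and let $i\to\infty$. All the products are taken in fixed finite sums of spaces $V_\tau$, so we obtain $[q,[q,T(Y)]]=0$. By Lemma 2.1, $q$ is a scalar $\kappa$.

It remains to pass from $V$ to $u=\pi(g)v$. For any fixed $Y\in\g$, (2.7) gives
$$N(h;T(Y)v)=-Q_1(P_{\tau_0}T(Y)^2v,v)-Q_{\delta_Y1}(T(Y)v,v)\le CN+CN(h;T(Y)v)^{1/2}N^{1/2}.$$
Hence $N(h;T(Y)v)\le CN$. Since $T(Y)u=\pi(g)T(g^{-1}Y)v$, also $N(h;T(Y)u)\le CN$.

Let $\xi_l$ be an orthonormal basis of the Lie algebra of $K$ for an invariant inner product, and let $c_\tau$ be the eigenvalue of $-\sum d\rho(\xi_l)^2$ on $V_\tau$. The operators $d\rho(\xi_l)$ and $T(\xi_l)$ differ by scalars. Thus
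$$\sum_\tau c_\tau N'(h;P_\tau u)=\sum_lN'(h;d\rho(\xi_l)u)\le CN.$$
Only finitely many $c_\tau$ lie below any given bound. So the series $N'(h;u)/N=\sum_\tau N'(h;P_\tau u)/N$ converges uniformly in $i$, and its limit is $\kappa\sum_\tau\|P_\tau u\|^2=\kappa$.\qed

The next lemma compares two scales by squeezing $M$ locally in one direction.

{\bf Lemma 2.4.} {\it There is a constant $C_0$ with the following property. For each $t\ge2$ there is a compactly supported probability measure $\mu_t$ on $G$ such that
$$N'(h/t)\le C_0\,t\int_GN'(h;\pi(g)^{-1}v)\,d\mu_t(g)\qquad(0<h\le1).$$}

{\bf Proof.} In this proof the constants are also independent of $t$. Put $s=r+m$. For a linear functional $\ell$ on $\g$, let $\|\ell\|_{(h)}$ be its norm on the complexification of $\HH^s$. It suffices to prove
$$\|\ell\|_{(h/t)}^2\le C_0\,t\int\|\ell\circ g\|^2_{(h)}\,d\mu_t(g).\eqno(2.10)$$
The lemma follows by summing over the functionals $\ell(X)=\la T(X)v,u\ra$, where $u$ runs through an orthonormal basis of $H$.

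Cover $M$ by the unit balls of finitely many charts identified with $\R^n$, and take a subordinate partition of unity. It is enough to bound $\|\psi\ell\|^2_{(h/t)}$ for each member $\psi$ of the partition, and then to average the resulting measures. For a functional $f$ supported in the unit ball of a chart, we have uniformly
$$\|f\|^2_{(h)}\asymp h^{n+2}\int|\hat f(\xi)|^2(1+h^2|\xi|^2)^{-s}\,d\xi.\eqno(2.11)$$

For a unit vector $\theta\in\R^n$, let $A=A_\theta$ multiply $\theta$ by $1/t$ and fix $\theta^\perp$. For $|a|\le2$, choose $g=g_{\theta,a}\in G$, continuous in $(\theta,a)$, which equals $y\mapsto Ay+a$ on the unit ball. The time-one flows of a linear field and of a constant field, both cut off outside the ball of radius $3$, provide such elements.

Fix a smooth real function $\chi\ne0$ supported in the open unit ball. Put $f=\psi\ell$ and $f_a(x)=\chi(A^{-1}(x-a))f(x)$, so that $f_a=0$ for $|a|>2$. Then
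$$f_a\circ g=\chi\cdot(\psi\circ g)\cdot(\ell\circ g).$$
The derivatives of $\chi\cdot(\psi\circ g)$ are bounded independently of $t$, since $\|A\|\le1$. Moreover, $f_a\circ g$ is the functional $y\mapsto(\det A)Af_a(Ay+a)$. Use (2.11), together with $\det A=t^{-1}$ and $|Az|\ge t^{-1}|z|$. We obtain
$$\|\ell\circ g\|^2_{(h)}\ge C^{-1}h^{n+2}t^{-3}\int|\hat f_a(\xi)|^2(1+h^2|A\xi|^2)^{-s}\,d\xi.$$
By Plancherel's formula,
$$\int|\hat f_a(\xi)|^2\,da=(2\pi)^{-n}t^{-2}\int|\hat\chi(A(\xi-\eta))|^2|\hat f(\eta)|^2\,d\eta.$$
Also $1+h^2|A\xi|^2\le2(1+h^2|A\eta|^2)(1+|A(\xi-\eta)|^2)$. Integrating first in $\xi$, we get
$$\int_{|a|\le2}\|\ell\circ g_{\theta,a}\|^2_{(h)}\,da\ge C^{-1}h^{n+2}t^{-4}\int|\hat f(\eta)|^2(1+h^2|A_\theta\eta|^2)^{-s}\,d\eta.$$

For each $\eta$, we have $|A_\theta\eta|^2\le2|\eta|^2/t^2$ whenever the angle between $\theta$ and $\eta$ is at most $1/t$. These $\theta$ form a set of measure at least $C^{-1}t^{1-n}$. So the integral of the right side over $\theta$ is at least
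$$C^{-1}t^{-1}(h/t)^{n+2}\int|\hat f(\eta)|^2(1+(h/t)^2|\eta|^2)^{-s}\,d\eta.$$
By (2.11), this proves (2.10).\qed

{\bf Lemma 2.5.} {\it $N(h)=O(h^{-3/2})$ as $h\to0$.}

{\bf Proof.} Let $Z_a$ be the $L^2$-normalized eigenfields. Then
$$N(h)=h^{n+2}\sum_a(1+h^2\lambda_a)^{-r}\|T(Z_a)v\|^2,\eqno(2.12)$$
and $N'(h)$ is the same sum with $r+m$ in place of $r$.

We claim that for each $t\ge2$ and $\eta>0$ there is a constant $C$ such that
$$N'(h/t)\le C_0\,t\,N'(h)+\eta N(h)+Ch^{-1}\qquad(0<h\le1).\eqno(2.13)$$
Suppose that $h_i$ violates this with $C=i$. By (2.12), $N'(h/t)\le t^{2(r+m)}N(h)$. Hence $h_iN(h_i)\to\infty$, and so $h_i\to0$. Pass to a subsequence as in Lemma 2.3. Then $N'(h_i)/N(h_i)\to\kappa$. By Lemma 2.4, (2.6) and dominated convergence, $\limsup N'(h_i/t)/N(h_i)\le C_0t\kappa$. This contradicts the choice of $h_i$.

Put $d=2r-n-4$. From (2.12) we also obtain
$$N(h)\le Ch^{-d},\qquad N(h)\le C\sum_{k\ge0}2^{-k(d+2)}N'(2^{-k}h).\eqno(2.14)$$
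For the first bound, use $(1+h^2\lambda_a)^{-r}\le h^{-2(r-1)}(1+\lambda_a)^{-(r-1)}$ and (2.2). For the second, compare the term of index $a$ with the corresponding term of $N'(2^{-k}h)$, where $k\ge0$ is minimal with $h^2\lambda_a\le4^k$.

For $0<\varepsilon<1$, put
$$\omega(h)=h^{3/2}\min(1,h/\varepsilon)^{d-3/2},\qquad\Phi=\sup_{0<h\le1}\omega(h)N'(h).$$
The first bound in (2.14) shows that $\Phi<\infty$. Since $\omega(h)\le2^{kd}\omega(2^{-k}h)$, the second gives $\omega(h)N(h)\le C_1\Phi$, with $C_1$ independent of $\varepsilon$.

Choose $t$ and $\eta$ such that $C_0t^{-1/2}+\eta C_1\le\frac12$. We have $\omega(h/t)\le t^{-3/2}\omega(h)$, and $N'$ is bounded on $[1/t,1]$. So (2.13) yields $\Phi\le\frac12\Phi+C$, with $C$ independent of $\varepsilon$. Thus $\omega(h)N(h)\le2CC_1$. Now let $\varepsilon\to0$.\qed

{\bf Proof of Lemma 2.2.} Work in a chart identified with $\R^n$. For $|x|<1$ and $k\ge0$, take $h=2^{-k}$. Let $\nu_k(x)$ be the supremum of $\|T(X)v\|$ over the fields $X$ supported in the open ball $B(x,h)$ with $\|X\|_r\le1$. This is a lower semicontinuous function of $x$.

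Fields supported in disjoint balls are orthogonal. So the sum of $\nu_k(x)^2$ over the points of any translate of the lattice $2h\Z^n$ is at most $N(h)$. Averaging over the translates, and using Lemma 2.5 and $n\ge2$, we get
$$\int_{|x|<1}\nu_k(x)^2\,dx\le Ch^nN(h)\le C2^{-k/2}.$$
Hence $\sum_k\nu_k(x)<\infty$ at some point $x$, which we take as the origin.

For a field $Z$ supported in the open unit ball, put $Z_{(k)}(y)=2^{-k}Z(2^ky)$. Its norm in $\HH^r$, for $h=2^{-k}$, is bounded in $k$. Therefore
$$\sum_k\|T(Z_{(k)})v\|<\infty.\eqno(2.15)$$
Choose such a field $D$ equal to $-(\log2)y$ on $U=B(0,\frac12)$, and put
$$g_k=\exp D_{(k)}\cdots\exp D_{(0)},\qquad w_k=\pi(g_k)^{-1}v.$$
Then $\|w_k-w_{k-1}\|\le\|T(D_{(k)})v\|$. By (2.15), $w_k$ converges to a unit vector $w$.

On $U$, the map $g_k$ is multiplication by $2^{-k-1}$. So if $Y$ is supported in $U$, then
$$\|\pi(\exp Y)w_k-w_k\|\le\|T(Y)w_k\|=\|T(Y_{(k+1)})v\|\longrightarrow0.$$
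Thus $w\in H^U$.\qed

\sect{\S3. Proof of Theorem 1.2}

We keep the assumptions of \S2. Let $e(U)$ be the orthogonal projection onto $H^U$. A vector lies in $H^U$ if and only if it is orthogonal to $T(Y)H^\infty$ for all $Y$ supported in $U$. By partitions of unity, $H^{\bigcup U_i}=\bigcap H^{U_i}$. Also $\pi(g)e(U)\pi(g)^{-1}=e(gU)$. The projection $e(U)$ belongs to the von Neumann algebra generated by the flows supported in $U$. So $e(U)$ and $e(U')$ commute when $U$ and $U'$ are disjoint.

{\bf Lemma 3.1.} {\it All the projections $e(U)$ commute.}

{\bf Proof.} We first show that $H^{W\setminus\Sigma}=H^W$ for any open set $W$ and any closed smooth hypersurface $\Sigma\subset M$. Let $w\in H^{W\setminus\Sigma}$. Around a point of $W\cap\Sigma$, take coordinates $(y,z)\in\R^{n-1}\times\R$ on a subset of $W$, with $\Sigma=\{z=0\}$. Put $U_t=\{|y|<1,\ |z|<t\}$ for $0<t\le1$.

There is a field $\psi(y)\beta(z)\partial_z$, supported away from $\Sigma$, whose time-one flow maps $U_t$ onto $U_1$. This flow fixes $w$, so $\|e(U_t)w\|=\|e(U_1)w\|$. Since $e(U_1)\le e(U_t)$, we get $e(U_t)w=e(U_1)w$.

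Let $c_t$ be the flow of a field equal to $\partial_z$ near $\overline{U_1}$. For small $t>0$ we have $c_t^{-1}U_t\subset W\setminus\Sigma$, so $\pi(c_t)w\in H^{U_t}$. Hence
$$\la\pi(c_t)w,w\ra=\la\pi(c_t)w,e(U_t)w\ra=\la\pi(c_t)w,e(U_1)w\ra.$$
Letting $t\to0$ gives $w\in H^{U_1}$. These sets $U_1$ cover $W\cap\Sigma$, so $w\in H^W$.

Now let $U$ be a coordinate ball with smooth boundary, and let $W$ be any open set. By the above, $e(W)=e(W\cap U)\,e(W\setminus\overline U)$. The first factor dominates $e(U)$, and the second belongs to a set disjoint from $U$. So both commute with $e(U)$. Every open set is a union of such balls, and the lemma follows.\qed

Let $\FF$ be the compact metric space of closed subsets of $M$, with the Hausdorff metric and with $\emptyset$ as an isolated point. There is a unique projection-valued measure $\PP$ on $\FF$ such that
$$e(U)=\PP\{F\mid F\cap U=\emptyset\}\qquad\text{for all open }U.\eqno(3.1)$$
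To construct it, take a countable base $\{U_i\}$ of $M$ and the joint spectral measure of the $e(U_i)$ on $\{0,1\}^{\mathbb N}$. Push it forward by the map $(\epsilon_i)\mapsto F=M\setminus\bigcup_{\epsilon_i=1}U_i$. If $U_l$ is covered by $U_{i_1},\dots,U_{i_k}$, then $e(U_{i_1})\cdots e(U_{i_k})\le e(U_l)$. By compactness, outside a null set, $F\cap U=\emptyset$ holds exactly when $\epsilon_l=1$ for all $l$ with $\overline{U_l}\subset U$. This gives (3.1).

The sets in (3.1) are closed under intersection and generate the Borel sets. So $\PP$ is unique, and therefore $\pi(g)\PP(A)\pi(g)^{-1}=\PP(gA)$ for every Borel set $A$.

{\bf Lemma 3.2.} {\it Either $H$ is trivial, or $K$ is transitive on $M$ and $\PP$ is concentrated on the one-point sets.}

{\bf Proof.} Let $A\subset\FF$ be a $K$-invariant Borel set. The projection $q=\PP(A)$ commutes with $K$, so it preserves $V$. For $K$-finite $Y$ and $w\in V$, the vectors $w$ and $qw$ are smooth, and so
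$$[T(Y),q]w=\lim_{t\to0}t^{-1}\bigl(\PP(\exp(tY)A)-\PP(A)\bigr)w.$$
The operators on the right commute with $q$. Thus $[q,[q,T(Y)]]=0$, and Lemma 2.1 shows that $q$ is $0$ or $1$.

Since $\FF/K$ is a compact metric space, it follows that $\PP$ is concentrated on a single $K$-orbit $KF$. This orbit is the support of $\PP$, so it is stable under $G$. Hence every set $gF$ is the image of $F$ under an isometry of $M$.

As $n\ge2$, the group $G$ can carry any finite set of points to any other of the same size. If $F$ is infinite, some $gF$ therefore contains a prescribed finite set. So $F$ is $\varepsilon$-dense for every $\varepsilon>0$, and $F=M$. Then $e(U)=0$ for all nonempty $U$, contrary to Lemma 2.2. If $F$ is finite with at least two points, some $gF$ has a smaller minimal distance than $F$, which is impossible.

If $F=\emptyset$, then $e(M)=1$ and $H$ is trivial. Otherwise $F=\{x\}$, and $Kx=Gx=M$.\qed

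This proves part (1) of the theorem. Suppose now that $H$ is nontrivial. Then $M=K/L$, where $L$ is the stabilizer of $x_0$, and $\PP$ is a $K$-covariant projection-valued measure on $M$.

By Mackey's imprimitivity theorem [12], there is a unitary representation $E$ of $L$ such that $H$ is the space of $L^2$-sections of $\mathcal E=K\times_LE$, with $\PP$ acting by multiplication. By Frobenius reciprocity, $E$ has finite $L$-multiplicities, and the values $u(x_0)$ with $u\in V$ are dense in $E$. By Sobolev's inequality on $K$, every $u\in H^\infty$ is a smooth section, and
$$\|u(x_0)\|\le C\sum_{k\le\dim K}\ \sum_{l_1,\dots,l_k}\|d\rho(\xi_{l_1})\cdots d\rho(\xi_{l_k})u\|.\eqno(3.2)$$

Let $j_g$ be the Jacobian of $g\in G$. The covariance of $\PP$ gives
$$j_g(x)\,\la(\pi(g)u)(gx),(\pi(g)u')(gx)\ra=\la u(x),u'(x)\ra\qquad(u,u'\in H^\infty)$$
for almost all $x$, and hence for all $x$. So there are unique unitary maps $\sigma(g,x):\mathcal E_x\to\mathcal E_{gx}$ with
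$$(\pi(g)u)(gx)=j_g(x)^{-1/2}\sigma(g,x)u(x).\eqno(3.3)$$
They define an action of $G$ on $\mathcal E$. In particular, $\sigma(g)=\sigma(g,x_0)$ is a unitary representation of $G_0$ on $E$. By (3.2), the function $g\mapsto(\pi(g)u)(x_0)$ is continuous, and it can be differentiated along smooth paths. So $\sigma$ is continuous. On $\wt L$ it is the given action of $L$ multiplied by a character, so it is admissible.

{\bf Lemma 3.3.} {\it The representation $\sigma$ is trivial on $\ker\gamma$.}

{\bf Proof.} For $d\ge1$, let $\g^{(d)}$ consist of the fields whose $d$-jet at $x_0$ vanishes. Let $G^{(d)}$ be the identity component of the group of elements of $G_0$ whose $d$-jet at $x_0$ is that of the identity. The kernel of $\gamma$ is the fiber of $G\to\wt\Fr$, so it is connected. Thus $\ker\gamma=G^{(1)}$. Differentiating (3.3) along paths, we see that $\sigma$ is trivial on $G^{(d)}$ if
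$$(T(Y)u)(x_0)=0\qquad\text{for all }Y\in\g^{(d)},\ u\in V.\eqno(3.4)$$

If $Y$ is supported in $U$, then $T(Y)u$ is orthogonal to $H^U$, so it vanishes outside $U$ by (3.1). Hence the distribution $Y\mapsto(T(Y)u)(x_0)$ is supported at $x_0$. By (3.2) and (2.2), its order is at most $r_0+\dim K$ for every $u\in V$. So (3.4) holds for large $d$.

Suppose that $d\ge1$ and that $\sigma$ is trivial on $G^{(d+1)}$. Then $Y\mapsto\sigma(\exp Y)$ is a unitary representation of the finite dimensional vector group $W=\g^{(d)}/\g^{(d+1)}$. Its spectral measure on $W^*$ is covariant under $G_0$, which acts on $W$ through the differential at $x_0$.

Give $W^*$ an $L$-invariant norm, and let $\Omega$ be the self-adjoint operator on $E$ defined by this norm through the spectral measure. The spectral projections of $\Omega$ preserve the finite dimensional $L$-isotypic components. So $\Omega$ is diagonalizable, with countably many eigenvalues. On the other hand, $G_0$ contains elements whose differential is any positive scalar. These act on $W$ by all positive scalars, so the set of eigenvalues is invariant under dilations. Therefore $\Omega=0$.

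Thus $\sigma(\exp Y)=1$ for $Y\in\g^{(d)}$, which implies (3.4). The lemma follows by descending induction on $d$.\qed

By Lemma 3.3, $E$ is a unitary representation of $J$, and $\mathcal E=G\times_{G_0}E=\wt\Fr\times_JE$. Formula (3.3) says that $H\cong\TT(E)$. A proper nonzero closed $J$-submodule of $E$ would give one of $H$, so $E$ is irreducible.

Conversely, let $K$ be transitive, and let $E$ be an irreducible unitary representation of $J$ which is admissible for $\wt L$. The smooth $J$-equivariant maps $\wt\Fr\to E$ give a dense space of smooth vectors in $\TT(E)$, whose values are dense in each fiber. The restriction of $\TT(E)$ to $\wt K$ is induced from $\wt L$, and the kernel of $\wt K\to K$ acts by scalars. By Frobenius reciprocity, $\TT(E)$ is a unitary Harish-Chandra module.

The space $\TT(E)^U$ consists exactly of the sections vanishing on $U$. Indeed, if $u$ is fixed, then $\|u\|^2$ is an absolutely continuous finite measure invariant under the flows supported in $U$. These flows can shrink any small ball in $U$ into a set of arbitrarily small volume, so the measure vanishes on $U$. In particular, $\TT(E)$ is nontrivial.

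Let $E'$ be a second such representation, and let $I:\TT(E)\to\TT(E')$ be a bounded $G$-map. Both $I$ and $I^*$ preserve the spaces of locally fixed vectors, so $I$ commutes with multiplication by functions. It also preserves smooth vectors, which are continuous sections. Hence $\|(Iu)(x_0)\|\le\|I\|\,\|u(x_0)\|$ for smooth $u$. So $I$ induces a bounded $J$-map $E\to E'$, and by transitivity this map determines $I$.

By Schur's lemma, $\TT(E)$ is simple, and $\TT(E)\cong\TT(E')$ only if $E\cong E'$. This completes the proof of Theorem 1.2.\qed

{\bf Proof of Corollary 1.3.} For the sphere, $\wt\Fr=\mathrm{Spin}(n+1)\times_{\mathrm{Spin}(n)}J$, where $J$ is the connected double cover of $GL^+(n,\R)$. Thus $J$ is the product of $\R$ and a connected semisimple group with finite center, whose maximal compact subgroup is $\wt L=\mathrm{Spin}(n)$. By Harish-Chandra [5], every irreducible unitary representation of such a semisimple group is admissible for its maximal compact subgroup. This proves (1).

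For the torus, $J=\Z^n\times\R\times\wt{SL}(n,\R)$, where the last factor is the universal cover, and $\wt L=\Z^n$ is central. So an admissible irreducible $E$ is finite dimensional. It is then trivial on $\wt{SL}(n,\R)$, and hence is a unitary character of $\Z^n\times\R$. The two factors give the flat line bundle and the imaginary part of $b$.\qed

\sect{Reference}
\small\parskip 3pt

[1] Y. Billig and V. Futorny, ``Classification of irreducible representations of Lie algebra of vector fields on a torus,'' {\sl J. Reine Angew. Math.} {\bf 720}(2016), 199--216.

[2] V. Chari and A. Pressley, ``Unitary representations of the Virasoro algebra and a conjecture of Kac,'' {\sl Compositio Math.} {\bf 67}(1988), 315--342.

[3] R. Goodman and N. R. Wallach, ``Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$,'' {\sl J. Funct. Anal.} {\bf 63}(1985), 299--321.

[4] D. Grantcharov and V. Serganova, ``Simple weight modules with finite weight multiplicities over the Lie algebra of polynomial vector fields,'' {\sl J. Reine Angew. Math.} {\bf 792}(2022), 93--114.

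[5] Harish-Chandra, ``Representations of a semisimple Lie group on a Banach space. I,'' {\sl Trans. Amer. Math. Soc.} {\bf 75}(1953), 185--243.

[6] R. S. Ismagilov, ``On unitary representations of the group of diffeomorphisms of a compact manifold,'' {\sl Math. USSR-Izv.} {\bf 6}(1972), 181--209.

[7] B. Janssens and M. Niestijl, ``Generalized positive energy representations of the group of compactly supported diffeomorphisms,'' {\sl Comm. Math. Phys.} {\bf 406}(2025).

[8] V. G. Kac, ``Some problems on infinite-dimensional Lie algebras and their representations,'' in {\sl Lecture Notes in Math.} {\bf 933}, 117--126, Springer, 1982.

[9] A. A. Kirillov, ``Unitary representations of the group of diffeomorphisms and of some of its subgroups,'' {\sl Selecta Math. Soviet.} {\bf 1}(1981), 351--372.

[10] R. Lu and Y. Xue, ``Classification of simple Harish-Chandra modules over the generalized Witt algebras,'' arXiv:2308.02822.

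[11] R. Lu and K. Zhao, ``Classification of irreducible weight modules over higher rank Virasoro algebras,'' {\sl Adv. Math.} {\bf 206}(2006), 630--656.

[12] G. W. Mackey, ``Imprimitivity for representations of locally compact groups I,'' {\sl Proc. Nat. Acad. Sci. USA} {\bf 35}(1949), 537--545.

[13] O. Mathieu, ``Classification of Harish-Chandra modules over the Virasoro Lie algebra,'' {\sl Invent. Math.} {\bf 107}(1992), 225--234.

[14] F. I. Mautner, ``Geodesic flows on symmetric Riemann spaces,'' {\sl Ann. of Math.} {\bf 65}(1957), 416--431.

[15] K.-H. Neeb, ``On differentiable vectors for representations of infinite dimensional Lie groups,'' {\sl J. Funct. Anal.} {\bf 259}(2010), 2814--2855.

[16] E. Nelson, ``Analytic vectors,'' {\sl Ann. of Math.} {\bf 70}(1959), 572--615.

[17] Y. Su, ``Classification of simple Harish-Chandra modules over the high rank Virasoro algebras,'' arXiv:math/9906116.

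[18] Y. Su, ``Classification of Harish-Chandra modules over the higher rank Virasoro algebras,'' {\sl Comm. Math. Phys.} {\bf 240}(2003), 539--551.

[19] A. M. Vershik, I. M. Gelfand and M. I. Graev, ``Representations of the group of diffeomorphisms,'' {\sl Russian Math. Surveys} {\bf 30}:6(1975), 1--50.

\end{document}
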